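# Sorting with lg n! + Õ(n^{4/5}) comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sorting n keys takes at least lg n! comparisons on average. We give a randomized algorithm that uses lg n! + O(n^{4/5} log^{6/5} n) comparisons on every input, both in expectation and with high probability. To our knowledge, this is the first bound whose excess over lg n! is polynomially smaller than n. Using the algorithm as the base case of QuickMergesort, we improve the bound of Edelkamp, Weiß and Wild within the same time and space. We also obtain a polynomial saving with only O(1) extra words.

## 1. Introduction

Keys are distinct, and lg is the binary logarithm. The *redundancy* of a sorting algorithm is its number of comparisons minus

$$\lg n! = n\lg n-n\lg e+O(\log n),\qquad \lg e\approx1.4427.$$

Time and space refer to a word RAM with Θ(log n)-bit words and unit-cost random integers. Keys are accessed only by comparisons and swaps.

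### Previous results

- MergeInsertion, due to Ford and Johnson [3], uses at most about n lg n − 1.329n comparisons in the worst case. Stober and Weiß [7] proved an average of at most n lg n − 1.4005n + o(n). Iwama and Teruyama [4] reached the average-case coefficient −1.4106 by combining MergeInsertion with the insertion of pairs.
- Edelkamp, Weiß and Wild [2] used their QuickXsort scheme to obtain n lg n − 1.4106n + o(n) comparisons on average, with O(n log n) time and O(log n) extra words. Their journal version has the coefficient −1.4112. The bound on the redundancy is then about 0.0315n.
- Sergeev [6] proved that lg n! + o(n) comparisons suffice, even in the worst case. His explicit remainder is O(n/log^{1/5} n); we quote this rate from memory, and no proof below depends on it. This is the best previous result we know of, also for the average case.
- Xu and Chick [8] recently gave an in-place algorithm with n lg n + O(n) comparisons and O(n) moves. They optimize moves rather than the linear term.

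The optimal linear coefficient is therefore known. The question we address is the order of growth of the redundancy.

### New results

All our algorithms always sort correctly. The bounds hold for every input, with probabilities taken over the algorithm's random choices.

**Theorem 1.** There is a randomized sorting algorithm that uses

$$\lg n!+O(n^{4/5}\log^{6/5}n)$$

comparisons, both in expectation and with probability 1 − O(1/n). It takes O(n log² n) time and O(n) words.

Fixing the random choices gives a deterministic decision tree with the same average-case bound.

**Theorem 2.** For every 2 ≤ b ≤ n, one can sort with expected redundancy O(n b^{−1/5} log^{6/5} b), expected time O(n log n + n log² b), and O(b log b + log n) extra bits.

In particular, the following bounds hold with O(n log n) expected time. The middle row is the setting of [2].

| Extra words | Choice of b | Expected redundancy |
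|---|---|---|
| O(1) | lg n / lg lg n | O(n (log log n)^{7/5} / log^{1/5} n) |
| O(log n) | lg² n / lg lg n | O(n (log log n)^{7/5} / log^{2/5} n) |
| n^{o(1)} | 2^{6√(lg n)} | O(n / 2^{√(lg n)}) |

**Theorem 3.** For every fixed 0 < γ ≤ 1, one can sort with O(1) extra words, expected time O(n^{1+γ}), and expected redundancy O(n^{1−γ/15} log n).

We do not improve Sergeev's deterministic worst-case bound. We also do not claim that the exponent 4/5 is optimal or that the algorithms are practical.

### The idea

Binary insertion loses nothing when the number of possible positions is a power of two. Suppose we double the length of a sorted list by inserting new keys. A key known to lie in some range of the list can wait until that range has grown to a power of two. The size of the range thus gives the key a deadline. All deadlines can be met, almost without waste, if they are evenly spread over time in every part of the list.

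We produce such deadlines with a procedure on pairs of keys. It wastes almost no information, and it shifts the logarithm of each deadline by a Laplace-distributed amount. We apply it once to all keys and once more to a suitably chosen half. Lemma 6 shows that this half can be chosen to give exactly the required distribution.

Several ingredients are borrowed. Timing insertions to match powers of two goes back to [3]. Searching for one key of an ordered pair at square-root quantiles is used in [4]. Sergeev [6] also removes rounding losses by treating new keys in groups. The new ingredient is the construction of the deadline distribution.

## 2. Setup

Theorem 1 follows from a doubling step.

**Proposition 4.** There is a constant M₀ with the following property. Let M ≥ M₀ be a power of two with M⁵ lg n ≤ n. Let n keys be independent and uniform on [0,1], and suppose the first N = ⌈n/2⌉ have been sorted. Then the other m = n − N keys can be inserted using at most

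$$\lg(n!/N!)+O((n/M)\log n)$$

comparisons with probability 1 − O(n^{−2}), and O(n log n) comparisons always.

We call the first N keys the *sample* and the others *new*. Put ε = 1/M and G = M⁴. For 0 < j < G, *pivot j* is the sample key q_j of rank ⌊j(N+1)/G⌋. Set q₀ = 0 and q_G = 1.

A *label* is an interval I = [i,j) ⊆ [0,G) with integer endpoints. Write

$$|I|=j-i,\qquad \hat I=[q_i,q_j),\qquad \lambda(I)=q_j-q_i .$$

The algorithm gives a key the label I only when it knows that the key lies in Î.

Let D = (1 + Aε)N/G, where A is a positive integer constant chosen in Section 6. Define

$$k(I)=\lceil \lg(D|I|)\rceil,\qquad \phi(I)=k(I)-\lg(D|I|)\in[0,1). \tag{1}$$

We call φ(I) the *phase* of I. It depends only on |I|, and we often view it as a point of the circle ℝ/ℤ. Informally, the range Î reaches 2^{k(I)} positions when the list has about 2^{φ(I)}N keys.

The implied constants in Sections 3–5 are absolute. In particular, they do not depend on A. We always assume that M₀ is large enough.

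## 3. Changing phases

### The pair procedure

The procedure Pair(I,g) takes two keys with the same label I. The rounding unit g is a positive integer that divides both endpoints of I and satisfies g ≤ 5ε²|I|.

Rescale I to [0,1). To *test a key at t*, take the point of I with rescaled coordinate t, round it to a multiple of g, and compare the key with that pivot. The rounding error is at most g, which is at most 5ε² after rescaling. Relative to the left endpoint of I, the rounding depends only on t, g and |I|.

1. Compare the two keys. Call the larger x and the smaller y.
2. Start with [α,β) = [0,1). While β − α > ε, test x at √((α²+β²)/2) and replace [α,β) by the part indicated by the test.
3. Put u = (α+β)/2, and let j ≥ 0 be least with u2^{−j} ≤ ε. The points hu2^{−j}, for integers 0 < h < 2^j, divide [0,1) into 2^j cells, the last of which extends to 1. Locate y among these cells by binary search, using j tests.
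4. Let X and Y be the labels found for x and y, with their rounded endpoints. The procedure *succeeds* if X and Y are disjoint, and *fails* otherwise.

On success, Y lies to the left of X, so it is not the last cell. Conversely, any two keys in X̂ and Ŷ produce this outcome. This gives the following fact.

> **Product property.** Each successful outcome is exactly the event that one specified key lies in X̂ and the other lies in Ŷ. If the keys were independent and uniform on Î, then given this outcome they are independent and uniform on X̂ and Ŷ.

We also run the procedure in an *ideal model*. There the keys are real numbers in I, and pivot j is the number j itself.

Put a = ln 2, and define a probability density on ℝ/ℤ by

$$\kappa(s)=\sum_{h\in\mathbb Z}a\,4^{-|s+h|}=\tfrac{4a}{3}\left(4^{-s}+4^{s-1}\right)\qquad(0\le s\le1).$$

It is Lipschitz on the circle and satisfies

$$4a/3\le\kappa\le5a/3. \tag{2}$$

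**Lemma 5.**

(a) Pair always uses O(log M) comparisons. On success, |X| and |Y| lie in [ε|I|/5, 2ε|I|], and the number of comparisons is

$$\lg\frac{|I|}{|X|}+\lg\frac{|I|}{|Y|}+O(\varepsilon).$$

(b) In the ideal model, let the keys have independent rescaled positions V and W. Let W be uniform on [0,1). Let V be uniform either on [0,1) or on a progression {(h+θ)/Q : h = 0,…,Q−1}, where Q ≥ M/5 and 0 ≤ θ < 1. Then, for 0 ≤ t ≤ 1, the probability that Pair succeeds and gives the first key a label of phase at most t is

$$\int_0^t\kappa(s-\phi(I))\,ds+O(\varepsilon).$$

In particular, Pair fails with probability O(ε).

*Proof.* (a) Each test point in step 2 lies at a fraction between 1/2 and 1/√2 of the current interval. Hence step 2 makes i = O(log M) tests and ends with ε/4 < β − α ≤ ε. Also j ≤ lg M. On success we have j ≥ 1, so ε/2 < u2^{−j} ≤ ε.

Rounding changes these lengths by at most 10ε². It therefore preserves the order of the test points and gives the stated bounds on |X| and |Y|.

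Each test in step 2 halves β² − α², so at the end 2u(β − α) = 2^{−i}. Consequently,

$$\frac{|X|}{|I|}=\frac{2^{-i-1}}{u}\,(1+O(\varepsilon)),\qquad \frac{|Y|}{|I|}=u\,2^{-j}\,(1+O(\varepsilon)). \tag{3}$$

The product of these ratios is 2^{−(1+i+j)}(1+O(ε)), and the procedure makes 1 + i + j comparisons.

(b) Couple V with a uniform variable V′ on [0,1), independent of W, so that |V − V′| ≤ 5ε. Put U = max(V′,W).

Except with probability 20ε, we have |V′ − W| > 10ε. Assume this holds. Then V and V′ lie on the same side of W, and the rescaled keys satisfy x − y > 5ε. Since |x − u| ≤ ε, the last cell in step 3 starts at or after x − 3ε and does not contain y. Thus X and Y both have rescaled length at most 2ε. They are disjoint, so Pair succeeds.

Moreover, |u − U| ≤ 6ε and U > 10ε, so lg u = lg U + O(ε/U). By (1) and (3), the new phase of the first key is

$$\phi(I)+S+O(\varepsilon\,2^{|S|})\pmod 1,$$

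where S = lg U if V′ > W, and S = −lg U otherwise.

Without conditioning, S is symmetric, and Pr(|S| > s) = Pr(U < 2^{−s}) = 4^{−s} for s ≥ 0. So S has density a4^{−|s|}, and S modulo 1 has density κ.

The error term affects whether the phase is at most t only if φ(I) + S is within O(ε2^{|S|}) of 0 or t modulo 1. The probability that this happens and h ≤ |S| < h+1 is O(ε2^h4^{−h}). Summing over h ≥ 0 gives O(ε). ∎

### Choosing the keys for a second round

We want a fraction 2^t − 1 of the new keys to have phase at most t. The target density is therefore

$$\nu(s)=a\,2^s\qquad(0\le s<1),$$

which satisfies a ≤ ν ≤ 2a. Below, ∗ denotes convolution on ℝ/ℤ.

**Lemma 6.** Let φ₀ ∈ [0,1) and μ(s) = κ(s − φ₀). There is a function p: [0,1) → [0,1], Lipschitz on this interval with an absolute constant, such that

$$(1-p)\mu+\kappa*(p\mu)=\nu. \tag{4}$$

*Proof.* Let 𝒮 be the set of bounded measurable functions σ ≥ 0 with ∫σ = 1/2. It is complete in the supremum norm. Define

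$$T\sigma=\mu+\kappa*\sigma-\nu .$$

For σ ∈ 𝒮, (2) gives 2a/3 ≤ κ∗σ ≤ 5a/6. Hence Tσ ≥ 4a/3 + 2a/3 − 2a = 0. Also ∫Tσ = 1/2, so T maps 𝒮 into itself.

If ∫f = 0, then κ∗f = (κ − 4a/3)∗f. The kernel κ − 4a/3 is nonnegative and has integral 1 − 4a/3 < 1/10. Thus T is a contraction and has a fixed point σ ∈ 𝒮. It satisfies

$$\mu-\sigma=\nu-\kappa*\sigma\ge a-5a/6>0 .$$

So p = σ/μ takes values in [0,1] and satisfies (4).

Finally, p = 1 − (ν − κ∗σ)/μ. The functions ν, κ∗σ and μ are bounded and Lipschitz on [0,1) with absolute constants, and μ ≥ 4a/3. Hence p is Lipschitz as claimed. ∎

## 4. The doubling step

Let φ₀ be the phase of labels of length M³, and take p from Lemma 6.

**Stage 0.** For each new key, independently choose an offset s uniformly from {0, M, 2M, …, M³−M}. Use lg M comparisons to locate the key among the pivots s + hM³, for 1 ≤ h ≤ M−1. If it lies below the first or above the last of these pivots, set it aside. Otherwise it receives a label [s + hM³, s + (h+1)M³).

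**Stage 1.** Pair up keys with equal labels I, and run Pair(I,M) on each pair. Then independently *select* each key of a successful pair with probability p(φ(I′)), where I′ is its new label. An approximation to this probability within ε, depending only on |I′|, is sufficient.

**Stage 2.** Pair up selected keys with equal labels I, and run Pair(I,1) on each pair. Keys that were not selected keep their labels.

In Stages 1 and 2, we set aside the keys of failed pairs and the keys that need a partner but get none.

**Stage 3.** Insert the labelled keys into the sorted list in order of nondecreasing phase. Insert each by binary search in the part of the current list between the two pivots of its label. Finally, insert the keys that were set aside by ordinary binary search.

By Lemma 5(a), the labels produced in Stage 1 have lengths in [M²/5, 2M²], and their endpoints are multiples of M. The condition on g therefore holds in both stages, and every label used has length at least M/25.

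There are O(M³) possible labels after Stage 0 and O(M⁴) after Stage 1. Maximal pairings thus leave O(M⁴) = O(εn) keys without a partner. The analysis applies to any pairing rule that depends only on earlier random choices and comparison outcomes and leaves O(εn) keys without a partner.

## 5. The distribution of phases

### One key in the ideal model

Consider the following *ideal process*. A point Z is uniform on the circle ℝ/Gℤ. Choose an offset s as in Stage 0, and give Z the arc [s + hM³, s + (h+1)M³) that contains it. All M arcs are allowed here. Then take Z through Stages 1 and 2 in the ideal model. Whenever it needs a partner, supply a fresh point uniform on its label.

Let π(I) be the probability that the process ends with label I. By the product property, Z is uniform on its current label, given the outcomes so far.

**Lemma 7.** For every point z and every t ∈ [0,1],

$$F_z(t):=\sum_{I\ni z,\ \phi(I)\le t}\pi(I)\frac{G}{|I|}=2^t-1+O(\varepsilon).$$

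*Proof.* F_z(t) is the probability, given Z = z, of ending with a label of phase at most t.

Let w(ℓ) be the unconditional probability that Stage 1 succeeds and gives Z a label of length ℓ. The process is invariant under rotation by M, and all endpoints of such labels are multiples of M. So each of the G/M possible arcs of length ℓ has probability w(ℓ)M/G. Given Z = z, each of the ℓ/M such arcs containing z has probability w(ℓ)M/ℓ. This has two consequences.

First, given Z = z, the length after Stage 1 still has distribution w. By Lemma 5(b), Stage 1 therefore succeeds with phase at most v with probability

$$\int_0^v\mu(s)\,ds+O(\varepsilon)\qquad(0\le v\le1). \tag{5}$$

Second, given Z = z and the length ℓ, the rescaled position of z in its label is uniform on a progression with Q = ℓ/M ≥ M/5 terms. The selection probability depends only on ℓ. Hence Lemma 5(b) applies to Stage 2.

It follows that, up to O(ε), F_z(t) is the integral of

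$$\psi(v)=(1-p(v))\,\mathbf 1[v\le t]+p(v)\int_0^t\kappa(s-v)\,ds$$

against the distribution of the phase after a successful Stage 1. The function ψ is bounded and has total variation O(1). Integration by parts, together with (5) and (4), gives

$$F_z(t)=\int_0^1\psi\mu+O(\varepsilon)=\int_0^t\big((1-p)\mu+\kappa*(p\mu)\big)+O(\varepsilon)=2^t-1+O(\varepsilon).\qquad∎$$

### One key with the actual pivots

For any label I, the length λ(I) is distributed as the r-th smallest of N uniform variables, where r = (N+1)|I|/G + O(1). Since (N+1)/G ≥ (M/2) lg n, we have r ≥ lg n. The Chernoff bound gives

$$(N+1)\lambda(I)=r+O(\sqrt{r\log n})$$

with probability 1 − O(n^{−4}). There are at most n² labels. So with probability 1 − O(n^{−2}),

$$G\lambda(I)=|I|+O\big(\sqrt{\varepsilon|I|}\big)\qquad\text{for all labels } I. \tag{6}$$

**From now on, fix a sample satisfying (6).** For |I| ≥ M/25, this gives Gλ(I) = (1+O(ε))|I|. For every label, it gives Gλ(I) ≤ (1+O(ε))|I| + O(1).

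The *real process* takes one uniform key through Stages 0–2 using the actual pivots. Whenever the key has label I and needs a partner, it gets a fresh one uniform on Î. Let π*(I) be the probability that it ends with label I.

**Lemma 8.** In the real process:

(a) The key is set aside with probability O(ε).

(b) Σ_I π*(I)φ(I) ≤ 2 − lg e + O(ε).

(c) Let J be a label with |J| ≥ M/25. The probability that the key lies in Ĵ and ends with a label of phase at most φ(J) is at most

$$\big(2^{\phi(J)}-1+O(\varepsilon)\big)\,|J|/G .$$

*Proof.* Compare the real and ideal processes step by step. In Stage 0, the ideal outcomes h = 0 and h = M−1 give no label in the real process. Their total ideal probability is 2ε. Every other outcome I has real probability M^{−2}λ(I) and ideal probability M^{−2}|I|/G.

A successful outcome of Pair has real probability λ(X)λ(Y)/λ(I)² and ideal probability |X||Y|/|I|². The selection probabilities are the same in both processes.

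By (6), corresponding probabilities agree up to a factor 1 + O(ε). The ideal process fails with probability O(ε), so (a) follows. We also obtain

$$\pi^*(I)\le(1+O(\varepsilon))\,\pi(I). \tag{7}$$

For (b), average Lemma 7 over z to get Σ_{φ(I)≤t} π(I) = 2^t − 1 + O(ε). Therefore

$$\sum_I\pi(I)\phi(I)=\int_0^1(2-2^t)\,dt+O(\varepsilon)=2-\lg e+O(\varepsilon),$$

and (7) gives the claim.

The probability in (c) equals

$$\sum_{\phi(I)\le\phi(J)}\pi^*(I)\,\frac{\lambda(I\cap J)}{\lambda(I)} .$$

By (6),

$$\frac{\lambda(I\cap J)}{\lambda(I)}\le(1+O(\varepsilon))\frac{|I\cap J|}{|I|}+O\Big(\frac1{|I|}\Big).$$

The last term is needed only when I meets J without being contained in it. Such an I contains the first or the last unit interval of J. By (7) and Lemma 7 with t = 1, these terms contribute O(1/G) = O(ε|J|/G) in total.

By (7), the main terms contribute at most

$$\frac{1+O(\varepsilon)}{G}\int_JF_z(\phi(J))\,dz .$$

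Lemma 7 now gives (c). ∎

### All keys together

The *result* of a key is the symbol ⊥ if the key is set aside. Otherwise it consists of the key's final label and its value.

**Lemma 9.** Let f map results to [0,1], and let f̄ be its mean in the real process. Let B ≥ max(m f̄, M² lg n/25). In the algorithm, let S be the sum of f over all new keys that are never left without a partner. Then, with probability at least 1 − 3n^{−4},

$$S\le m\bar f+96\,\varepsilon B .$$

*Proof.* The *state* of a key after Stage 0 is its label or ⊥. Its state after Stage 1 is its label together with its selection bit, or ⊥. For i = 0,1, let f_i be the conditional mean of f in the real process, given the state after Stage i. Let f₂ = f. In the algorithm, let S_i be the sum of f_i over the keys not left without a partner up to and including Stage i. Thus S₂ = S.

The sum S₀ has independent terms in [0,1] and mean m f̄.

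For i = 1,2, condition on all random choices and comparison outcomes before Stage i. This fixes the pairing. By the product property, the labelled keys are independent and uniform on their intervals. So S_i is a sum of independent terms in [0,2], with one term for each pair and one for each counted key that does not take part in the stage. Each counted key has the same transition law as in the real process. Dropping keys without a partner can only decrease the sum. Hence the conditional mean of S_i is at most S_{i−1}.

By Bernstein's inequality, a sum of independent terms in [0,2] with mean at most 2B exceeds its mean by Δ ≤ B with probability at most exp(−Δ²/(10B)). Take Δ = 32εB, which is at most B/2. Since ε²B ≥ (lg n)/25, this probability is at most n^{−4}. Apply the inequality successively to S₀, S₁ and S₂. ∎

## 6. Proofs of Proposition 4 and Theorem 1

*Proof of Proposition 4.* Every key takes part in O(log n) comparisons in Stages 0–2, and its own insertion costs O(log n). This proves the bound that always holds.

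Apply Lemma 9 to the quantities in Lemma 8. For (a) and (b), use B = n. For (c), use

$$B=2N|J|/G\ge n/(25M^3)\ge M^2\lg n/25 .$$

Add the O(εn) keys without a partner, and take a union bound over all J. With probability 1 − O(n^{−2}), the following statements all hold.

1. Only O(εn) keys are set aside.
2. The phases of the labelled keys sum to at most m(2 − lg e) + O(εn).
3. For every label J with |J| ≥ M/25, at most (2^{φ(J)} − 1 + O(ε))N|J|/G labelled keys lie in Ĵ and have phase at most φ(J).

Consider the insertion of a key with final label J. At most (N+1)|J|/G sample keys lie strictly between its two pivots. All new keys inserted earlier have phase at most φ(J). By statement 3, the number of possible positions is at most

$$2^{\phi(J)}(1+C\varepsilon)\,N|J|/G,$$

where C is an absolute constant independent of A. Choose A ≥ C. The number of positions is then at most 2^{φ(J)}D|J| = 2^{k(J)}, so the insertion takes at most k(J) comparisons.

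Stage 0 costs lg(G/M³) comparisons per key. Divide the cost of each successful run of Pair between its two keys as in Lemma 5(a). The charges to a key with final label J telescope to lg(G/|J|) + O(ε). By (1), its total cost, including its insertion, is at most

$$\lg(G/|J|)+k(J)+O(\varepsilon)=\lg N+\phi(J)+O(\varepsilon).$$

Charge failed runs to their keys. Each key that is set aside then costs O(log n) in total. By statements 1 and 2, the number of comparisons is at most

$$m(\lg N+2-\lg e)+O(\varepsilon n\log n).$$

Finally, m ∈ {N−1, N}, so

$$\lg(n!/N!)\ge\int_N^n\lg x\,dx=m(\lg N+2-\lg e)-O(1).\qquad∎$$

*Proof of Theorem 1.* We may assume n is large. Shuffle the input. The algorithm sees only the relative order of the keys, so we may now treat them as independent uniform variables.

Let n_i = ⌈n/2^i⌉, and let d be least with n_d ≤ n^{4/5}. Sort the first n_d keys by binary insertion, using at most lg(n_d!) + n_d comparisons. Then apply Proposition 4 to the prefixes of lengths n_{d−1}, …, n₀. For length n_i, take the largest power of two M with M⁵ lg n_i ≤ n_i.

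The factorial terms telescope. The errors sum to

$$\sum_i O\big(n_i^{4/5}\log^{6/5}n_i\big)=O\big(n^{4/5}\log^{6/5}n\big).$$

The total failure probability is O(n^{−8/5}). The algorithm always uses O(n log n) comparisons, so the bound also holds in expectation.

It remains to bound the time and space of one doubling step on n keys.

*Tables.* Before rounding, the decision tree of Pair depends only on M and has O(M²) nodes. The numbers α² and β² are dyadic rationals with O(log M) bits, so the stopping conditions can be decided exactly by squaring. We tabulate the test points to accuracy M^{−5}, which suffices for rounding with error at most g.

To tabulate p within ε, iterate the contraction of Lemma 6 O(log M) times from σ = 1/2, using Riemann sums on M² points. The iterates have uniformly bounded variation, so the accumulated error is O(M^{−2} log M). All tables take O(M⁵) = O(n) time and space.

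*Stages 0–2.* These take O(log n) time per key. Grouping keys by label and ordering them by phase require only sorting numbers of O(log n) bits, because 2^{φ(I)} is proportional to 2^{k(I)}/|I|. This uses no key comparisons.

*Stage 3.* Keep the list as a balanced tree of key indices with subtree sizes. Finding the rank of a pivot, accessing a given rank, and inserting at a given rank each take O(log n) time and no key comparisons. Thus each binary insertion takes O(log² n) time. At the end, permute the keys by swaps.

Summing over the doubling steps gives O(n log² n) time. The space is O(n) words. ∎

## 7. Small workspace

We use QuickMergesort with base cases, as in [1, 2]. The next lemma is a version of the transfer theorem of [2] with the error measured against lg n!.

**Lemma 10.** Let r(s) = s^c lg^d(2s), for constants 1/2 < c < 1 and d ≥ 0, and let 2 ≤ b ≤ n. Suppose an algorithm Z sorts any s ≤ b keys in time O(sτ) with expected redundancy O(r(s)). Then n keys can be sorted with expected redundancy O(n r(b)/b), in expected time O(n log n + nτ), using O(1) words beyond the workspace of Z.

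*Proof.* We first sort s keys using s other keys as a buffer. If s ≤ b, call Z. Otherwise let h be least with s/2^h ≤ b. Sort the 2^h blocks with boundaries ⌊is/2^h⌋ by Z, and merge them bottom-up. Each merge swaps one run into the buffer and merges it back by swaps. This needs O(1) words and only permutes the buffer.

The two runs in a merge differ in length by at most one. If their total length is v, the merge uses at most

$$v\le\lg\binom{v}{\lfloor v/2\rfloor}+\lg(v+1)$$

comparisons. The binomial coefficients telescope with the factorials of the block sizes. The terms lg(v+1) sum to O((s/b) log b). So in both cases the expected redundancy is

$$O\big(s\,r(b)/b+r(s)\big). \tag{8}$$

Now consider an unsorted segment whose length s exceeds a large constant. Choose a random sample of odd size k = Θ(√s), heapsort it, and partition the segment around the sample median using s − 1 comparisons. Sort the smaller side as above, with the larger side as the buffer. Repeat on the larger side. A final segment of constant length is sorted directly.

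Let L be the number of keys below the sample median. It has a shifted beta-binomial distribution (see [2]), with mean (s−1)/2 and variance (s−k)(s+1)/(4(k+2)). For P = L/(s−1), this gives E(2P−1)² = O(s^{−1/2}).

Let H be the binary entropy function. The standard inequalities $\binom vj\ge 2^{vH(j/v)}/(v+1)$ and H(P) ≥ 4P(1−P) give

$$\lg\frac{s!}{L!\,(s-1-L)!}\ge(s-1)H(P)\ge(s-1)\big(1-(2P-1)^2\big).$$

Thus the expected cost of sampling and partitioning exceeds the expectation of the left side by only O(√s log s) = O(r(s)).

The larger side has expected size at most 2s/3. By Jensen's inequality, the terms r(s) over all rounds have expected sum O(r(n)). The smaller sides have total size at most n. Adding (8) over all rounds and telescoping the factorials gives expected redundancy

$$O\big(n\,r(b)/b+r(n)\big)=O\big(n\,r(b)/b\big).$$

Sampling and partitioning take O(n) expected time, merging takes O(n log n), and the calls to Z take O(nτ). ∎

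*Proof of Theorem 2.* Let Z be the algorithm of Theorem 1. On at most b keys, it stores O(b) integers of O(log b) bits each, which we pack into words. Apply Lemma 10 with c = 4/5, d = 6/5 and τ = lg² b. ∎

*Proof of Theorem 3.* It suffices to sort n keys with O(1) words, O(n²) time and expected redundancy O(n^{14/15} log n). The theorem then follows from Lemma 10 with b = τ = ⌈n^γ⌉.

Run the algorithm of Theorem 1, but in the step of length n_i take the largest power of two M with M^{15} ≤ n_i. By Proposition 4, the expected redundancy is O(n^{14/15} log n). We first implement each step inside the array, using O(1) words and an auxiliary table of O(M⁷) words that is accessed O(M^{14}) times.

*Stages 0–2.* Group the new keys into classes according to their history. A history consists of the offset, the outcome of Stage 0, the selection bit, the outcomes of the key's runs of Pair, and its role in these runs. Stage 0 has M³ outcomes and Pair has O(M²). So there are O(M⁵) classes after Stage 1 and O(M⁷) after Stage 2.

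Keep each class contiguous, and store its position, size and label in the table. Pair neighbouring keys within each class. This leaves O(M⁵) = O(εn_i) keys without a partner, and array positions depend only on earlier random choices and comparison outcomes. Hence Proposition 4 still applies.

Carry out each random binary choice or test for a whole class at once, by an in-place two-way partition of its keys or of its adjacent pairs. The partition evaluates the choice or test once per member and needs O(1) table accesses. There are O(M⁷) such partitions. Separating the larger and smaller keys after Pair takes only swaps. The numerical tables of Section 6 need O(M⁵) further words and accesses.

*Stage 3.* First move the pivots out of the list into a separate sorted segment. Then repeat the following until all labelled classes are processed.

1. Scan the table for a remaining class of least phase.
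2. Rotate that class next to the list, and update the table.
3. Find the places of its two pivots in the list by binary search.
4. Insert its keys one at a time, by binary search between those places followed by shifting.

This takes O(M⁷) table accesses per class, hence O(M^{14}) in total. Locating the pivots costs O(M⁷ log n) extra comparisons. Removing the pivots only shortens the search ranges. We reinsert them together with the keys that were set aside.

*Removing the table.* We use Munro's encoding of bits by pairs of keys [5]. At the start, reserve O(n^{7/15} log n) keys, and represent each bit of the table by the relative order of two of them. A table access then costs O(log n) comparisons and swaps. Over all doubling steps, the accesses cost O(n^{14/15} log n) comparisons. At the end, insert the reserved keys by binary search, using O(n^{7/15} log² n) comparisons.

Only O(1) words remain outside the array. There are O(n) partitions, rotations and insertions, each taking O(n) time, so the total time is O(n²). ∎
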